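\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\scal}{scal}

\begin{document}

\title[Gauss maps and Willmore energy in nonpositive curvature]
{A Fenchel theorem for Gauss maps and the Willmore problem in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gauss map of a closed $m$-dimensional submanifold of $\R^N$ with nonpositive sectional curvature has volume at least $(2\pi)^m$. There is no restriction on the dimension, the codimension or the topology. The bound is sharp, and for $m=1$ it is Fenchel's inequality. As a consequence, the Clifford $m$-torus is the unique minimizer of the Willmore functional among all closed nonpositively curved submanifolds, and of the total mean curvature among all closed flat ones. These two statements were known for flat tori. For closed surfaces we prove a sharp inequality without any curvature assumption. It contains the Willmore conjecture for nonpositively curved surfaces of every genus and codimension.
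\end{abstract}

\maketitle

{\bf Keywords:} Willmore functional; Gauss map; Clifford torus; nonpositive curvature.

{\bf MSC(2020):} 53C42, 53A31, 53A07, 60E15.

\section{Introduction}

Fenchel \cite{Fenchel} and Borsuk \cite{Borsuk} proved that the Gauss map of a closed curve in $\R^N$ has length at least $2\pi$. Chern and Lashof \cite{CL} extended this to submanifolds by counting critical points of height functions. Their bound is attained by convex hypersurfaces. Inequalities whose extremals are \emph{products of circles} have turned out to be harder.

The best known one is the Willmore conjecture: a closed oriented surface of positive genus in $\R^N$, with mean curvature vector $H$, should satisfy
\begin{equation}\label{eq-conj}
\int_M|H|^2\,\dd M\geq 2\pi^2 .
\end{equation}
Up to a topological constant, the left side is the area of the conformal Gauss map. Its critical points, the Willmore surfaces, are described through this map in all codimensions by Dorfmeister and Wang \cite{DW}. Inequality \eqref{eq-conj} was proved for $N=3$ by Marques and Neves \cite{MN}. Recently it was proved for tori in all codimensions by Ni and Wang \cite{NW}, and for Lagrangian surfaces in $\mathbb C^2$ by Lee and Yeon \cite{LeeYeon}. For general genus and codimension it is open.

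For an immersion $x:M^m\to\R^N$ with second fundamental form $h$ and trace-free part $h^\circ$, the M\"obius invariant Willmore functional is
\[
\mathcal W(x)=\int_M|h^\circ|^m\,\dd M ,
\]
up to a constant factor \cite{Wang}. The natural competitor is the \emph{Clifford torus}. By this we mean any submanifold congruent to $S^1(r)\times\dots\times S^1(r)\subset\R^{2m}\subset\R^N$.

Several earlier results concern prescribed intrinsic geometry. Chen proved \eqref{eq-conj} for nonpositively curved surfaces in $\R^4$ \cite{Chen3} and for flat tori in $\R^N$ \cite{Chen5}. Li and Yau \cite{LY} treated flat tori by Fourier series, and Ammann \cite{Ammann} treated tori with small curvature integral. In higher dimensions, Ni, Wang and Xie \cite{NWX} recently found the sharp lower bound of $\mathcal W$ for flat $m$-tori. They also proved, for flat tori, Chen's conjecture that the Clifford torus minimizes $\int|H|^m$, and they showed that this conjecture fails for general tori when $m\geq3$.

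In this paper we show that neither flatness nor the topology of the torus is needed for the bound on $\mathcal W$. It follows from a Fenchel theorem for the ordinary Gauss map $G:M\to Gr_m(\R^N)$, $p\mapsto T_pM$. This map induces the third fundamental form $\III$, so its volume is $\vol(G)=\int_M\sqrt{\det\III}\,\dd M$. All manifolds below are connected and all immersions are smooth. Orientability is not assumed.

\begin{theorem}\label{thm-gauss}
Let $x:M^m\to\R^N$ be an isometric immersion of a closed manifold of nonpositive sectional curvature. Then
\[
\vol(G)\geq(2\pi)^m .
\]
Equality holds for every product of $m$ closed convex plane curves.
\end{theorem}

\begin{theorem}\label{thm-willmore}
Let $x$ be as in Theorem \ref{thm-gauss}, with $m\geq2$. Then:
\begin{enumerate}
\item $\int_M|h|^m\,\dd M\geq(4\pi^2m)^{m/2}$;
\item $\mathcal W(x)\geq\big(4\pi^2(m-1)\big)^{m/2}$;
\item if $M$ is flat, $\int_M|H|^m\,\dd M\geq(4\pi^2/m)^{m/2}$.
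\end{enumerate}
In each case equality holds if and only if $x$ is an embedding onto a Clifford torus.
\end{theorem}

For surfaces, positive curvature can be allowed at a sharp cost. Let $K^+$ be the positive part of the Gauss curvature.

\begin{theorem}\label{thm-surface}
Every closed surface immersed in $\R^N$ satisfies
\[
\int_M|H|^2\,\dd M+\Big(\frac\pi2-1\Big)\int_MK^+\,\dd M\geq2\pi^2 .
\]
Equality holds exactly for embedded round spheres and embedded Clifford tori. In particular, \eqref{eq-conj} holds in every genus and codimension when $K\leq0$.
\end{theorem}

We do not settle \eqref{eq-conj} for surfaces of higher genus whose curvature changes sign.

The proof of Theorem \ref{thm-gauss} has two parts.
\begin{enumerate}
\item \emph{From the submanifold to a random matrix (the classical part).} Let $A_\nu$ be the shape operator of a standard Gaussian normal vector $\nu$. Let $\D$ be the expectation of $\det A_\nu$ restricted to the event $A_\nu\geq0$. The argument of Chern and Lashof bounds $\int_M\D$ from below.
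\item \emph{A sharp bound for this expectation (the new part).} For $m=2$ the determinant is a quadratic form in $\nu$, and one can diagonalize it. This goes back to Chen, and Theorem \ref{thm-surface} refines his argument. For $m\geq3$ there is no such normal form, since the shape operators need not commute. We apply the heat flow to each eigenvalue separately. The Gauss equation and an inequality in two real variables then give a monotone quantity which joins $\D$ to its value on the Clifford torus.
\end{enumerate}
The interpolation is in the spirit of Slepian's comparison lemma \cite{Slepian} and of the heat flow proofs of Brascamp--Lieb inequalities \cite{CLL}. We normalize $h$ by minimizing its norm on an $SL(m)$-orbit, an idea taken from Kempf and Ness \cite{KN} and from Gurvits' operator scaling \cite{Gurvits}.

Section 2 contains the integral formula and a characterization of the Clifford torus. Section 3 proves the pointwise estimate, and Section 4 deduces the three theorems. The two-variable inequality is proved in the Appendix.

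\section{Closed submanifolds in $\R^N$}

\subsection{Second fundamental forms and height functions}

Let $T$ and $E$ be Euclidean vector spaces with $\dim T=m$, and let $h:T\times T\to E$ be symmetric and bilinear. For an orthonormal basis $\{e_i\}$ of $T$ put $h_{ij}=h(e_i,e_j)$. For $\nu\in E$ let $A_\nu$ be the symmetric matrix with entries $\langle h_{ij},\nu\rangle$. Set
\[
H=\frac1m\sum_ih_{ii},\qquad
\III_{ij}=\sum_k\langle h_{ik},h_{jk}\rangle,\qquad
|h|^2=\tr\III,
\]
\begin{equation}\label{eq-gauss}
K_{ij}=\langle h_{ii},h_{jj}\rangle-|h_{ij}|^2 .
\end{equation}
If $h$ is the second fundamental form of an immersion, then $K_{ij}$, $i\neq j$, is the sectional curvature of $e_i\wedge e_j$. The scalar curvature is $\scal=m^2|H|^2-|h|^2$. Hence
\begin{equation}\label{eq-tracefree}
|h^\circ|^2=|h|^2-m|H|^2=\frac{m-1}{m}|h|^2-\frac1m\scal .
\end{equation}

For a symmetric matrix $S$ with eigenvalues $\lambda_i$ we write $\det_+S=\prod_i\max(\lambda_i,0)$. This equals $\det S$ if $S\geq0$, and it vanishes otherwise.

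\begin{definition}\label{def-h}\
\begin{enumerate}
\item We call $h$ \emph{nonpositive} if $\langle h(X,X),h(Y,Y)\rangle\leq|h(X,Y)|^2$ for all $X,Y\in T$.
\item We say that $h$ is \emph{of Clifford type with curvature $\kappa>0$} if, in some orthonormal basis, $h_{ij}=0$ for $i\neq j$ and the vectors $h_{11},\dots,h_{mm}$ are orthogonal and of length $\kappa$.
\item We put $\D(h)=\E\,[\det_+A_\nu]$, where $\nu$ is a standard Gaussian vector in $E$.
\end{enumerate}
\end{definition}

An immersion has nonpositive sectional curvature if and only if $h$ is nonpositive at every point. The function $\D$ is continuous and homogeneous of degree $m$. If $h$ is of Clifford type, the diagonal entries of $A_\nu$ are independent, and $\D(h)=(2\pi)^{-m/2}\kappa^m$.

The next lemma is the Gaussian form of the argument in \cite{CL}.

\begin{lemma}\label{lem-CL}
Every immersion $x:M^m\to\R^N$ of a closed manifold satisfies
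\[
\int_M\D(h)\,\dd M\geq(2\pi)^{m/2}.
\]
\end{lemma}

\begin{proof}
The map $(p,\nu)\mapsto\nu$ from the normal bundle to $\R^N$ has Jacobian $|\det A_\nu|$. Given $v\in\R^N$, let $p$ be a minimum point of $\langle x,v\rangle$. Then $v$ is normal at $p$, and $A_v$ is the Hessian of $\langle x,v\rangle$ at $p$, so $A_v\geq0$. Thus the set $\{A_\nu\geq0\}$ is mapped onto $\R^N$. The area formula gives
\[
(2\pi)^{N/2}=\int_{\R^N}e^{-|v|^2/2}\,\dd v
\leq\int_M\int_{T_p^\perp M}{\det}_+A_\nu\;e^{-|\nu|^2/2}\,\dd\nu\,\dd M .
\]
The inner integral equals $(2\pi)^{(N-m)/2}\D(h)$.
\end{proof}

\subsection{A characterization of the Clifford torus}

The following lemma will be used for all the equality cases.

\begin{lemma}\label{lem-rigid}
Let $x:M^m\to\R^N$, $m\geq2$, be an immersion of a closed manifold. Assume that $h$ is of Clifford type at every point where $H\neq0$. Then $\kappa=\sqrt m\,|H|$ is a positive constant and
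\[
\kappa^m\vol(M)\geq(2\pi)^m .
\]
If equality holds, then $x$ is an embedding onto a Clifford torus.
\end{lemma}

\begin{proof}
The open set $\Omega=\{H\neq0\}$ is not empty, because $\R^N$ contains no closed minimal submanifold. On $\Omega$ the form $h$ is of Clifford type with curvature $\kappa$, and the induced metric $g$ is flat by the Gauss equation.

The vectors $\eta_i=h_{ii}$ are distinct, so the frame $\{e_i\}$ of Definition \ref{def-h} can locally be chosen smooth. Let $\{\theta_i\}$ be the dual frame, let $\omega_{ij}=\langle\nabla e_i,e_j\rangle$, and let $D$ be the normal connection. For distinct indices $i,j,k$ the Codazzi equations read
\[
D_{e_j}\eta_i=\omega_{ij}(e_i)(\eta_i-\eta_j),\qquad
\omega_{ij}(e_k)(\eta_i-\eta_j)=\omega_{ik}(e_j)(\eta_i-\eta_k).
\]
The $\eta_i$ are linearly independent, so the second equation gives $\omega_{ij}(e_k)=0$. Put $w=\log\kappa$. Pairing the first equation with $\eta_i$ gives $\omega_{ij}(e_i)=e_j(w)$. Therefore
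\begin{equation}\label{eq-omega}
\omega_{ij}=e_j(w)\theta_i-e_i(w)\theta_j,\qquad
\dd\theta_i=\sum_j\omega_{ij}\wedge\theta_j=\theta_i\wedge\dd w .
\end{equation}
It follows that the forms $\kappa\theta_i$ are closed, so $e^{2w}g$ is also flat. Comparing the two scalar curvatures yields
\[
\Delta w+\frac{m-2}{2}|\nabla w|^2=0\quad\text{on }\Omega .
\]
The set on which $\kappa$ attains its maximum over $M$ is closed and contained in $\Omega$. By the strong maximum principle it is open. Hence $\kappa$ is constant, $\Omega=M$, and $\omega_{ij}=0$ by \eqref{eq-omega}.

The universal cover of $M$ is thus $\R^m$, with coordinates $s_i$ such that $e_i=\partial/\partial s_i$. Since $h_{ij}=0$ for $i\neq j$, after a translation we have
\[
x=\gamma_1(s_1)+\dots+\gamma_m(s_m),\qquad \gamma_i(0)=0,
\]
where $\gamma_i$ has unit speed and constant curvature $\kappa$. For $i\neq j$ we have $\langle\gamma_i'(s),\gamma_j'(s')\rangle=0$ for all $s,s'$. So the curves $\gamma_i$ lie in mutually orthogonal subspaces $V_i$.

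A deck transformation preserves $x$, and hence permutes the lines $\R e_i$. It preserves each of them, because $\dd x(e_i)\in V_i$. So it has the form $s_i\mapsto\pm s_i+c_i$, and $\gamma_i(\pm s+c_i)=\gamma_i(s)$. The minus sign would force $\gamma_i'(c_i/2)=0$. Thus the deck transformations are translations by periods of the $\gamma_i$.

Since $M$ is compact, each $\gamma_i$ is closed, say with least period $\ell_i$, and $M$ covers $\prod_i\R/\ell_i\mathbb Z$. The Fenchel--Borsuk theorem gives $\kappa\ell_i\geq2\pi$, with equality only if $\gamma_i$ is a convex plane curve, which here means a circle. Hence $\kappa^m\vol(M)\geq\prod_i\kappa\ell_i\geq(2\pi)^m$. In the case of equality the covering is trivial and all the $\gamma_i$ are circles of radius $1/\kappa$.
\end{proof}

\section{Gaussian shape operators in nonpositive curvature}

This section is devoted to the following pointwise estimate.

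\begin{theorem}\label{thm-pointwise}
If $h$ is nonpositive, then $\D(h)\leq(2\pi)^{-m/2}\sqrt{\det\III}$.
\end{theorem}

We treat the case $\III=I$ first, and then reduce the general case to it.

\subsection{The heat flow on the eigenvalues}

Let $Z$ be a standard real Gaussian variable, with density $\varphi$. For $t>0$ put
\[
u_t(\lambda)=\E\max(\lambda+\sqrt t\,Z,0)=\sqrt t\,u_1(\lambda/\sqrt t).
\]
Since $u_1''=\varphi$, the function $u_t$ is entire. It satisfies $2\partial_tu_t=u_t''$ and $u_1(0)=(2\pi)^{-1/2}$. Moreover,
\begin{equation}\label{eq-ubounds}
0<u_t(\lambda)-\max(\lambda,0)\leq\sqrt t,\qquad 0<u_t'<1,\qquad 0<u_t''\leq t^{-1/2}.
\end{equation}
The quantity in the next lemma will measure the cost of non-commuting shape operators. Difference quotients are extended to the diagonal by continuity.

\begin{lemma}\label{lem-twopoint}
Write $u=u_t$. The function
\[
\delta_t(\lambda,\mu)=\frac{u''(\lambda)u(\mu)+u(\lambda)u''(\mu)}{2}-u'(\lambda)u'(\mu)
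-\frac{u'(\lambda)u(\mu)-u(\lambda)u'(\mu)}{\lambda-\mu}
\]
vanishes for $\lambda=\mu$ and is strictly positive for $\lambda\neq\mu$.
\end{lemma}

The proof is given in the Appendix.

For a symmetric $m\times m$ matrix $S$ with eigenvalues $\lambda_1,\dots,\lambda_m$, define
\[
U_t(S)=\det u_t(S)=f(\lambda_1,\dots,\lambda_m),\qquad f=\prod_{i=1}^mu_t(\lambda_i).
\]
As $u_1$ is entire, $U$ is smooth in $(t,S)$ for $t>0$. It extends continuously to $t=0$, with $U_0=\det_+$.

Write $f_i$ and $f_{ij}$ for the partial derivatives of $f$ with respect to the $\lambda_i$. In any orthonormal eigenbasis of $S$, and for any symmetric $B$, we have $\dd U_t(S)[B]=\sum_if_iB_{ii}$ and
\begin{equation}\label{eq-hessian}
\dd^2U_t(S)[B,B]=\sum_{i,j}f_{ij}B_{ii}B_{jj}+\sum_{i\neq j}\frac{f_i-f_j}{\lambda_i-\lambda_j}B_{ij}^2 .
\end{equation}
Indeed, if the $\lambda_i$ are distinct, the eigenvalues of $S+\varepsilon B$ are
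\[
\lambda_i+\varepsilon B_{ii}+\varepsilon^2\sum_{j\neq i}\frac{B_{ij}^2}{\lambda_i-\lambda_j}+O(\varepsilon^3).
\]
The general case follows by continuity among diagonal matrices. By \eqref{eq-ubounds}, the quantities $U_t$, $\partial_tU_t$, $\dd U_t$ and $\dd^2U_t$ grow at most polynomially in $S$, locally uniformly in $t>0$.

\begin{proposition}\label{prop-normalized}
Let $h$ be nonpositive with $\III=I$. Then $\D(h)\leq(2\pi)^{-m/2}$. Equality holds if and only if $h$ is of Clifford type.
\end{proposition}

\begin{proof}
Let $A_\alpha$ be the shape operators of an orthonormal basis of $E$, and set
\[
R_t(S)=\sum_\alpha\dd^2U_t(S)[A_\alpha,A_\alpha]-2\partial_tU_t(S).
\]
We evaluate this in an orthonormal eigenbasis of $S$. Since $2\partial_tU_t=\sum_if_{ii}$, formula \eqref{eq-hessian} gives
\[
R_t(S)=\sum_if_{ii}\big(|h_{ii}|^2-1\big)
+\sum_{i\neq j}f_{ij}\langle h_{ii},h_{jj}\rangle
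+\sum_{i\neq j}\frac{f_i-f_j}{\lambda_i-\lambda_j}|h_{ij}|^2 .
\]
The condition $\III=I$ holds in every orthonormal basis, so $|h_{ii}|^2-1=-\sum_{j\neq i}|h_{ij}|^2$. By \eqref{eq-gauss}, $\langle h_{ii},h_{jj}\rangle=K_{ij}+|h_{ij}|^2$. After symmetrizing in $i$ and $j$, the coefficient of $|h_{ij}|^2$ becomes
\[
-\frac{f_{ii}+f_{jj}}{2}+f_{ij}+\frac{f_i-f_j}{\lambda_i-\lambda_j}
=-\delta_t(\lambda_i,\lambda_j)\prod_{k\neq i,j}u_t(\lambda_k).
\]
We arrive at the identity
\begin{equation}\label{eq-key}
R_t(S)=\sum_{i\neq j}\Big(u_t'(\lambda_i)u_t'(\lambda_j)K_{ij}-\delta_t(\lambda_i,\lambda_j)|h_{ij}|^2\Big)\prod_{k\neq i,j}u_t(\lambda_k).
\end{equation}
Since $K_{ij}\leq0$, Lemma \ref{lem-twopoint} shows that $R_t\leq0$.

Now consider
\[
\psi(\tau)=\E\,U_{1-\tau}(\sqrt\tau\,A_\nu),\qquad 0\leq\tau\leq1 .
\]
By \eqref{eq-ubounds} and dominated convergence, $\psi$ is continuous. Its endpoint values are $\psi(0)=(2\pi)^{-m/2}$ and $\psi(1)=\D(h)$. For $0<\tau<1$ the polynomial bounds allow us to differentiate under the expectation and to use Gaussian integration by parts, $\E[\nu_\alpha F]=\E[\partial F/\partial\nu_\alpha]$. With $S=\sqrt\tau A_\nu$ and $t=1-\tau$ we find
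\[
\psi'(\tau)=\E\Big[\frac{1}{2\sqrt\tau}\sum_\alpha\nu_\alpha\,\dd U_t(S)[A_\alpha]-\partial_tU_t(S)\Big]
=\frac12\,\E\,R_t(S)\leq0 .
\]
This proves the inequality.

Suppose that equality holds. Then $\psi'(1/2)=0$. As $R_{1/2}$ is continuous and nonpositive, $R_{1/2}(A_\nu)=0$ for every $\nu\in E$. By \eqref{eq-key} and Lemma \ref{lem-twopoint}, in every orthonormal eigenbasis of $A_\nu$ we have $K_{ij}=0$ for $i\neq j$, and $h_{ij}=0$ whenever $\lambda_i\neq\lambda_j$.

The second condition says that $A_\nu$ commutes with all shape operators. Since $\nu$ is arbitrary, the shape operators have a common orthonormal eigenbasis. In this basis $h_{ij}=0$ and $\langle h_{ii},h_{jj}\rangle=K_{ij}=0$ for $i\neq j$, while $|h_{ii}|^2=\III_{ii}=1$. So $h$ is of Clifford type. The converse was noted after Definition \ref{def-h}.
\end{proof}

\subsection{Normalization of the second fundamental form}

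For $L\in SL(T)$ put $h^L(X,Y)=h(LX,LY)$. Its shape operators are $L^tA_\nu L$. Hence $\D(h^L)=\D(h)$. Also, $h^L$ is nonpositive whenever $h$ is.

\begin{proof}[Proof of Theorem \ref{thm-pointwise}]
We first show that every nonpositive $h$ satisfies
\begin{equation}\label{eq-norm}
\D(h)\leq\Big(\frac{|h|^2}{2\pi m}\Big)^{m/2}.
\end{equation}
Let $h_0:T\times T\to\R^m$ be of Clifford type with curvature $1$ in the basis $\{e_i\}$. For $\varepsilon>0$ put $k=h\oplus\varepsilon h_0$, with values in $E\oplus\R^m$. Then $k$ is nonpositive, and
\[
|k^L|^2\geq\varepsilon^2\sum_i|L^te_i|^4\geq\frac{\varepsilon^2}{m}\big(\tr L^tL\big)^2 .
\]
So $L\mapsto|k^L|^2$ attains a positive minimum on $SL(T)$, at some $L_0$.

Let $\III_0$ be the third fundamental form of $k^{L_0}$. For a symmetric trace-free $B$, the derivative of $|k^{L_0\exp(sB)}|^2$ at $s=0$ is $4\tr(B\,\III_0)$. This vanishes for all such $B$. Therefore $\III_0=\kappa^2I$, where $0<m\kappa^2\leq|k|^2$. Proposition \ref{prop-normalized}, applied to $k^{L_0}/\kappa$, gives
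\[
\D(k)=\D(k^{L_0})\leq(2\pi)^{-m/2}\kappa^m\leq\Big(\frac{|k|^2}{2\pi m}\Big)^{m/2}.
\]
Letting $\varepsilon\to0$ proves \eqref{eq-norm}.

If $\III$ is singular, then $h(X,\cdot)=0$ for some $X\neq0$, and $\D(h)=0$. Otherwise choose the basis so that $\III$ is diagonal, with entries $c\,d_i$, where $c=(\det\III)^{1/m}$ and $\prod_id_i=1$. For $L=\mathrm{diag}(d_i^{-1/4})\in SL(T)$ we have
\[
|h^L|^2=\sum_{i,j}\frac{|h_{ij}|^2}{\sqrt{d_id_j}}
\leq\frac12\sum_{i,j}|h_{ij}|^2\Big(\frac1{d_i}+\frac1{d_j}\Big)
=\sum_i\frac{\III_{ii}}{d_i}=mc .
\]
Applying \eqref{eq-norm} to $h^L$ finishes the proof.
\end{proof}

\section{The Gauss map and the Willmore functional}

\subsection{Submanifolds of arbitrary dimension}

\begin{proof}[Proof of Theorem \ref{thm-gauss}]
Lemma \ref{lem-CL} and Theorem \ref{thm-pointwise} give
\[
(2\pi)^m\leq(2\pi)^{m/2}\int_M\D(h)\,\dd M\leq\int_M\sqrt{\det\III}\,\dd M .
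\]
For a product of plane curves with curvatures $\kappa_i$ we have $\sqrt{\det\III}=\prod_i|\kappa_i|$. If the curves are convex, the integral is $(2\pi)^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-willmore}]
We combine Theorem \ref{thm-pointwise}, the inequality of the arithmetic and geometric means, and \eqref{eq-tracefree} with $\scal\leq0$. At every point,
\begin{equation}\label{eq-chain}
(2\pi)^{m/2}\D(h)\leq\sqrt{\det\III}\leq\Big(\frac{|h|^2}{m}\Big)^{m/2}\leq\Big(\frac{|h^\circ|^2}{m-1}\Big)^{m/2}.
\end{equation}
By Lemma \ref{lem-CL} the integral of the left side is at least $(2\pi)^m$. This proves (1) and (2). If $M$ is flat, then $|h|=m|H|$, so (3) is the same as (1).

The product of $m$ unit circles has $|h|^2=m$, $|h^\circ|^2=m-1$ and volume $(2\pi)^m$. By scale invariance, every Clifford torus gives equality in all three statements.

Conversely, equality in (2) or (3) implies equality in (1). By continuity, the first two inequalities in \eqref{eq-chain} are then equalities at every point. The second one gives $\III=\kappa^2I$ with $\kappa^2=|h|^2/m$. Where $\kappa>0$, the first one and Proposition \ref{prop-normalized} show that $h$ is of Clifford type with curvature $\kappa$. Where $\kappa=0$ we have $H=0$. So Lemma \ref{lem-rigid} applies. Equality in (1) reads $\kappa^m\vol(M)=(2\pi)^m$, and hence $x$ is an embedding onto a Clifford torus.
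\end{proof}

\begin{remark}\
\begin{enumerate}
\item The theorems apply to submanifolds of $S^{N-1}\subset\R^N$. For example, by (3), every closed flat minimal submanifold of a unit sphere has at least the volume of the minimal Clifford torus of the same dimension. Since $\mathcal W$ is M\"obius invariant, inequality (2) holds as soon as some M\"obius image of $x$ is nonpositively curved.
\item The proof of Lemma \ref{lem-CL} only uses points at which a nonzero height function attains its minimum. So the inequalities in Theorem \ref{thm-gauss} and in (1), (2) need the curvature assumption only at points on the boundary of the convex hull of $x(M)$.
\item Some curvature assumption is necessary in Theorem \ref{thm-gauss}, even for tori. A circular torus of revolution in $\R^3$ has $\vol(G)=\int|K|\,\dd M=8\pi<4\pi^2$.
\end{enumerate}
\end{remark}

\subsection{Surfaces of arbitrary genus}

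In dimension two the mean curvature can take the place of $|h|$.

\begin{lemma}\label{lem-surface}
Let $m=2$ and $K=K_{12}$. Then
\[
\pi\D(h)\leq|H|^2+\Big(\frac\pi2-1\Big)K^+ .
\]
If equality holds, then $H=0$, or $h^\circ=0$, or $h$ is of Clifford type.
\end{lemma}

\begin{proof}
Put $a=\frac12(h_{11}-h_{22})$ and $b=h_{12}$. The quadratic form
\[
q(\nu)=\det A_\nu=\langle H,\nu\rangle^2-\langle a,\nu\rangle^2-\langle b,\nu\rangle^2
\]
has trace $K$. The symmetry $\nu\mapsto-\nu$ gives $2\D(h)=\E\,q^+$. If $q\leq0$, the inequality is clear, and equality forces $H=0$.

Otherwise $q$ has exactly one positive eigenvalue $\mu$, and $\mu\leq|H|^2$. In suitable orthonormal coordinates,
\[
q=\mu Z_0^2-\sum_{j\geq1}\beta_jZ_j^2,\qquad \beta_j\geq0,\qquad \beta:=\sum_j\beta_j=\mu-K,
\]
where the $Z_j$ are independent standard Gaussian variables. For $s\geq0$ let $\Psi(s)=\E(Z^2-sZ'^2)^+$, with $Z,Z'$ independent standard Gaussians. If $\beta>0$, then $q$ is the convex combination $\sum_j(\beta_j/\beta)(\mu Z_0^2-\beta Z_j^2)$. Hence $\E\,q^+\leq\mu\Psi(\beta/\mu)$. This is also true for $\beta=0$.

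The function $\Psi$ is strictly convex and strictly decreasing. We have $\Psi(0)=1$, and a rotation by $\pi/4$ gives $\Psi(1)=\E|ZZ'|=2/\pi$. Therefore
\[
\Psi(s)\leq\frac2\pi+\Big(1-\frac2\pi\Big)(1-s)^+,
\]
with equality only for $s=0$ and $s=1$. It follows that
\[
\pi\D(h)\leq\mu+\Big(\frac\pi2-1\Big)K^+\leq|H|^2+\Big(\frac\pi2-1\Big)K^+ .
\]

Suppose that equality holds. Then $\mu=|H|^2$, which forces $H$ to be orthogonal to $a$ and $b$. Moreover $\beta=|a|^2+|b|^2$ is either $0$ or $\mu$. In the first case $h^\circ=0$. In the second case $K=0$. The Cayley--Hamilton theorem then gives $\III=2A_H-KI=\kappa^2I$ with $\kappa^2=2|H|^2$, and $\D(h)=\kappa^2/(2\pi)$. By Proposition \ref{prop-normalized}, $h$ is of Clifford type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-surface}]
Integrating Lemma \ref{lem-surface} and using Lemma \ref{lem-CL} gives the inequality. A round sphere has $\int|H|^2=\int K^+=4\pi$. A Clifford torus has $\int|H|^2=2\pi^2$ and $K=0$. So both give equality.

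Conversely, suppose that equality holds. Then equality holds in Lemma \ref{lem-surface} at every point. Hence $\{H\neq0\}$ is the disjoint union of two sets. On the first, $h^\circ=0$ and $K=|H|^2$. On the second, $h$ is of Clifford type and $K=0$. Both are open, because $K/|H|^2$ is continuous.

Assume that the first set is not empty. By the Codazzi equations, $|H|$ is a positive constant on each of its components. Such a component is therefore closed, and so equals $M$. Thus $x$ is totally umbilical. It covers a round sphere, and hence is an embedding onto it.

If the first set is empty, Lemma \ref{lem-rigid} applies. Since $K=0$, we have $\kappa^2\vol(M)=2\int|H|^2\,\dd M=4\pi^2$. So $x$ is an embedding onto a Clifford torus.
\end{proof}

\begin{remark}
Theorem \ref{thm-surface} shows that for $m=2$ the inequality in Theorem \ref{thm-willmore}\,(3) holds for all nonpositively curved metrics. We do not know whether this is true for $m\geq3$.
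\end{remark}

\section{Appendix: Proof of Lemma \ref{lem-twopoint}}

On the diagonal the difference quotient in $\delta_t$ equals $u''u-(u')^2$, so $\delta_t(\lambda,\lambda)=0$. The function $\delta_t$ is symmetric, and $\delta_t(\lambda,\mu)=\delta_1(\lambda/\sqrt t,\mu/\sqrt t)$. So we may assume $t=1$ and $\lambda>\mu$.

Introduce the orthonormal coordinates $s=(\lambda+\mu)/\sqrt2$ and $r=(\lambda-\mu)/\sqrt2$, and put $P=u_1(\lambda)u_1(\mu)$. Since $\partial_\lambda-\partial_\mu=\sqrt2\,\partial_r$, we have
\[
\delta_1=P_{rr}-\frac1rP_r .
\]
Now $P$ is the convolution of $\max(\lambda,0)\max(\mu,0)$ with the standard Gaussian density of the plane. This density is rotation invariant. The function being convolved equals $\frac12(s^2-r^2)$ for $|r|<s$, and it vanishes elsewhere. Thus
\[
P=\frac12\int_0^\infty F_b(r)\,\varphi(b-s)\,\dd b,\qquad
F_b(r)=\int_{-b}^b(b^2-z^2)\,\varphi(z-r)\,\dd z .
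\]
The first two derivatives of $F_b$ are $O(b^3)$ uniformly in $r$, so we may differentiate under the integral.

Put $J=\int_{-b}^b\varphi(z-r)\,\dd z$. Integrating by parts and using $\varphi'(z)=-z\varphi(z)$, we obtain
\begin{align*}
F_b'(r)&=-2\int_{-b}^bz\,\varphi(z-r)\,\dd z=-2rJ+2\varphi(b-r)-2\varphi(b+r),\\
F_b''(r)&=-2J+2b\big(\varphi(b-r)+\varphi(b+r)\big).
\end{align*}
The terms containing $J$ cancel in $rF_b''-F_b'$. Since $\varphi(b\mp r)=\varphi(b)e^{-r^2/2}e^{\pm br}$, what remains is
\[
rF_b''(r)-F_b'(r)=4\varphi(b)\,e^{-r^2/2}\big(br\cosh(br)-\sinh(br)\big).
\]
Consequently
\[
\delta_1(\lambda,\mu)=\frac{2e^{-r^2/2}}{r}\int_0^\infty\big(br\cosh(br)-\sinh(br)\big)\,\varphi(b)\,\varphi(b-s)\,\dd b .
\]
Here $r>0$, and $y\cosh y>\sinh y$ for $y>0$. Hence $\delta_1(\lambda,\mu)>0$. \hfill$\Box$

\end{document}
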